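# On the local spectrum of a ratio of matrices with shuffled rows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take two deterministic square matrices and permute the rows of the first one uniformly at random. We prove that this single shuffle produces Ginibre statistics. Near a point $z$, the rescaled eigenvalues of the ratio converge to the infinite Ginibre process as soon as one orthogonal projection, built from the two matrices and $z$, has a flat diagonal and is not degenerate. No independence, moment, density or smallest singular value assumption is made. The conditions hold at the non-real points inside the single ring for all real circulant matrices, and more generally for all real pairs commuting with a transitive group, however sparse. They also hold for fixed-degree random regular digraphs and for weighted sums of random permutations. The proof reveals the permutation one value at a time and shows that its last few values see a spherical ensemble. It combines a martingale of Schur complements, an entropy argument for approximate eigenvectors, and the maximality of $U(s)\times U(s)$ in $U(2s)$.

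## 1. Introduction

At the scale of their spacing, the eigenvalues of a large non-normal random matrix are expected to follow the infinite Ginibre process $\mathrm{Gin}_\infty$. This is the determinantal process with kernel $\pi^{-1}e^{z\bar w-(|z|^2+|w|^2)/2}$. For independent entries, this was proved in [TV] under four matching moments and in [MO, O1, DY] without them. Sparse matrices with $n^{\epsilon}$ nonzero entries per row are treated in [O2]. Chafaï, García-Zelada and Xu [CGX] obtained the same limit for the ratio of two Girko matrices, under four matching moments and a bounded density. Vianna [V] reduced the matching to two moments at the origin.

All these results need many independent entries in each row. When the randomness comes from permutations, the non-Hermitian results we know of concern global laws [ACW, BCZ]. Even the oriented Kesten–McKay law, conjectured in [BC], was settled only recently [HH]. We show here that exchangeability of the rows can replace independence altogether.

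Let $A,B$ be complex $n\times n$ matrices with $A^*A+B^*B$ invertible, and let $\Pi$ be a uniform random permutation matrix. The *eigenvalues of the shuffled ratio* are the zeros of $\zeta\mapsto\det(\Pi A-\zeta B)$, counted with multiplicity. For invertible $B$ they form the spectrum of $\Pi AB^{-1}$, and $B=I$ gives the spectrum of $\Pi A$.

### 1.1. Main results

Given $z\ne0$ and $p\in(0,1)$, put $q=1-p$ and $\omega=\sqrt{pq}$. Let $P$ be the orthogonal projection of $\mathbb C^n\oplus\mathbb C^n$ onto
$$W=\{(\sqrt p\,z^{-1}A\psi,\ \sqrt q\,B\psi):\psi\in\mathbb C^n\},\tag{1.1}$$
and set
$$R=\frac1\omega\left(P-\begin{pmatrix}pI&0\\0&qI\end{pmatrix}\right)=\begin{pmatrix}R_{++}&R_{+-}\\R_{-+}&R_{--}\end{pmatrix},\qquad \theta=1-\frac1n\|R_{+-}\|_2^2 .$$
We use the following conditions, where $c_0\in(0,1/2)$ does not depend on $n$.

- **(C1)** *Flatness.* $p\in[c_0,1-c_0]$, and all but $n^{1/5}$ diagonal entries of $R$ have modulus at most $n^{-c_0}$.
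- **(C2)** *No locked pairs.* All but $o(n)$ off-diagonal entries of $R$ have modulus at most $1-c_0$.
- **(C3)** *Neither unitary nor real.* $\theta\ge c_0$, and the entrywise imaginary part of $R_{+-}$ satisfies $\|\operatorname{Im}R_{+-}\|_2^2\ge c_0n$.
- **(C4)** *Constant vector.* If $\mathbf 1$ is the constant unit vector, then $\|P(\sqrt q\,\mathbf 1,-\sqrt p\,\mathbf 1)\|\ge c_0$ and $\|(I-P)(\sqrt p\,\mathbf 1,\sqrt q\,\mathbf 1)\|\ge c_0$.

These conditions involve only the matrix $(p|z|^{-2}A^*A+qB^*B)^{-1}$, which is a resolvent at the macroscopic scale.

**Theorem 1.1 (From a shuffle to infinite Ginibre).** *Let $A,B,z,p$ be deterministic, depend on $n$, and satisfy (C1)–(C4). Put $\rho=pq(1-\theta)/(\theta|z|^2)$. Then, summing over the eigenvalues of the shuffled ratio,*
$$\sum_\lambda\delta_{\sqrt{n\rho}\,(\lambda-z)}\xrightarrow[n\to\infty]{\mathrm d}\mathrm{Gin}_\infty .\tag{1.2}$$

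By conditioning, the theorem applies to any random pair with $(\Pi A,B)\overset{\mathrm d}=(A,B)$ that satisfies the conditions with probability tending to one.

Define the singular values $t_i\in[0,\infty]$ of the ratio by requiring that the numbers $t_i^2/(1+t_i^2)$ be the eigenvalues of $A^*A(A^*A+B^*B)^{-1}$.

**Theorem 1.2 (Single ring for shuffled transitive matrices).** *Let $A,B$ be real and commute with a transitive group of permutation matrices. Suppose that the empirical distribution of the $t_i$ converges on $[0,\infty]$ to a law $\nu$ with $\nu((0,\infty))>0$. Let $z\notin\mathbb R$ satisfy*
$$\Big(\int t^{-2}\,\mathrm d\nu\Big)^{-1}<|z|^2<\int t^2\,\mathrm d\nu,\tag{1.3}$$
*and let $p=p(|z|^2)\in(0,1)$ be the solution of*
$$\int\frac{t^2-|z|^2}{pt^2+(1-p)|z|^2}\,\mathrm d\nu(t)=0 .\tag{1.4}$$
*Then (1.2) holds with $\rho=-p'(|z|^2)$. If moreover $\nu$ is not a Dirac mass and has no atom at $0$ or $\infty$, then the normalized empirical spectral distribution converges in probability to the law with density $\rho/\pi$ on the ring (1.3).*

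This density is the one that arises when $\Pi$ is replaced by a Haar unitary matrix [HL, GKZ].

**Example 1.3 (A sparse spherical ensemble).** Let $S$ be the cyclic shift, and shuffle the rows of $I+S$ and of $I-S$ independently. Each matrix has two nonzero entries per row. Here $\nu$ is the law of the modulus of a Cauchy variable, so $p=1/(1+|z|^2)$ and $\rho=(1+|z|^2)^{-2}$. At every non-real point, this ratio has the local limit found in [CGX, Theorem 1.1] for Girko matrices.

**Example 1.4 (Regular digraphs).** Fix $d\ge2$. Let $B=I$, and let $A$ be the direct sum of $n/d$ all-ones blocks of size $d$. The nonzero eigenvalues of $\Pi A$ are those of the $d$-regular directed configuration model on $n/d$ vertices. We get (1.2) for all non-real $z$ with $|z|<\sqrt d$, with $\rho=d(d-1)/(d^2-|z|^2)^2$.

**Example 1.5 (Sums of permutations).** Let $A=c_1\Pi_1+\dots+c_d\Pi_d$, with fixed real weights and independent uniform permutation matrices. Let $\nu$ be the law of $|c_1u_1+\dots+c_du_d|$ for free Haar unitaries $u_i$. The eigenvalues of $A$ satisfy (1.2) at every non-real $z$ obeying (1.3), with $\rho=-p'(|z|^2)$.

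The proof of Theorem 1.1 has three steps. We impose the $n$ constraints encoded by $\Pi$ one at a time. When about $s$ of them remain, the eigenvalue problem has become a holomorphic curve in the Grassmannian of $s$-planes of $\mathbb C^{2s}$. First, a martingale argument determines the shape of this curve (Section 4). Second, the law of the curve becomes invariant under $U(2s)$ (Sections 5 and 6). Third, a randomly rotated curve of this shape behaves like the spherical ensemble (Section 2).

### 1.2. Comments and open problems

**1.2.1. Origin of the ideas.** The entropy method for almost eigenvectors is due to Backhausz and Szegedy [BS]. Bulk universality for undirected regular graphs of fixed degree was proved in [OA, HHW]. In [OA], Gaussian eigenvector values already serve to turn a discrete switching symmetry into a continuous one; the conclusion there relies on a local law and on Dyson Brownian motion, which we do not use. Our martingale is in the spirit of the method of characteristics [SW] and of the progressive exposure in [SSS]. The heat flow in Section 5 comes from proofs of the Brascamp–Lieb inequality [CLL, CC]. Averaging determinants through exterior powers is taken from [MSS, HPS]. The expansion in principal minors in Section 2 is close to that of [V].

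**1.2.2. The conditions.** Some non-degeneracy is necessary. A unitary ratio has its spectrum on a circle, and a real ratio has a conjugation symmetry at real points; (C3) excludes both. Condition (C4) keeps $z$ away from an eigenvalue carried by the constant vector.

**1.2.3. What is not proved.** We do not treat real points of real matrices, the edge of the ring, or the points $0$ and $\infty$. In particular we say nothing about the spectral radius. Without (C1), we expect Ginibre statistics with a different intensity, but our method does not give this.

### 1.3. Conventions and notation

Point processes converge for the vague topology. We write $\|\cdot\|$ for the operator or Euclidean norm, and $\|\cdot\|_k$ for the Schatten norms. On a space split into a positive and a negative half, $E_\pm$ are the two projections, and
$$E=E_+-E_-,\qquad \Lambda=pE_++qE_-,\qquad \operatorname{tr}_\pm X=\operatorname{tr}E_\pm X.$$
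The compression of $X$ to a subspace $\mathcal C$ is $X_{\mathcal{CC}}$. The symbols $O_{\mathbb P}$ and $o_{\mathbb P}$ denote bounds in probability. A Gaussian law is *circular* if it is invariant under multiplication by phases. Shannon and differential entropies are $\mathsf H$ and $\mathsf h$.

## 2. The spherical ensemble

Let $\Gamma_0,\Gamma_1$ be independent $s\times s$ matrices with i.i.d. standard complex Gaussian entries. The spectrum of $\sqrt s\,\Gamma_0\Gamma_1^{-1}$ converges to $\mathrm{Gin}_\infty$; see [K] and the Gaussian case of [CGX, Theorem 1.1]. We need a stable form of this fact.

**Lemma 2.1.** *Let $F_s$ be deterministic holomorphic maps from $\{|w|<r\}$ to $s\times s$ matrices, with $F_s(0)=0$. Suppose that there are matrices $J_s$ with*
$$\sup_w\|F_s(w)-wJ_s\|_2\to0,\qquad \|J_s\|_2\to1,\qquad \|J_s\|_4\to0 .$$
*Then the zeros of $\det(\Gamma_0+\Gamma_1F_s(w))$ converge in law to $\mathrm{Gin}_\infty$ restricted to this disc.*

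*Proof.* Write $\Gamma_0=UDV^*$ with increasing singular values. The zeros are those of
$$f_s=\det(I+X),\qquad X=D^{-1}\Gamma F_sV,$$
where $D$, the Haar matrix $V$ and the Gaussian matrix $\Gamma=U^*\Gamma_1$ are independent.

Put $x_k=1/(sD_{kk}^2)$. The variable $1/x_1$ is standard exponential [E]. Delete $k$ rows of $\Gamma_0$. Interlacing and the mean $(s-k)/k$ of the resulting inverse Wishart trace give $\mathbb E\sum_{i>k}x_i\le1/k$. Markov's inequality along powers of two shows that $L=\sup_kk^{3/2}x_k$ is tight.

Expand $f_s=\sum_S\det X_{SS}$. Given $D$, the terms are orthogonal, because the rows of $\Gamma$ have independent uniform phases. Let $|S|=j$ and let $e_j$ be the $j$-th elementary symmetric function of the eigenvalues. Since $j!\,e_j(F_s^*F_s)\le\|F_s\|_2^{2j}$,
$$\mathbb E\big[|\det X_{SS}|^2\mid D\big]=\frac{s^j\,j!\,e_j(F_s^*F_s)}{\binom sj}\prod_{k\in S}x_k\le(CL)^j(j!)^{3/4}\prod_{k\in S}k^{-5/4}.$$
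The sum over $S\not\subset\{1,\dots,K\}$ is therefore at most $C_L\sum_{k>K}k^{-5/4}$. By Cauchy's formula, $f_s$ is approximated by the determinant of the upper $K\times K$ block, locally uniformly in $w$ and uniformly in $s$.

Fix $K$. The upper block of $sV^*J_s^*J_sV$ tends to $I$ in probability, since $\|J_s\|_4\to0$. Hence the upper block of $\sqrt s\,\Gamma F_s(w)V$ converges to $w$ times a Gaussian matrix independent of $D$. Along any subsequence on which $(x_k)$ converges in law, $f_s$ thus has a limit that equals $1$ at the origin and does not depend on the choice of $F_s$. The choice $F_s=wI/\sqrt s$ gives the spherical ensemble, and Hurwitz's theorem concludes. ∎

## 3. Proof of Theorem 1.1 and Theorem 1.2

### 3.1. Closing the links

Fix $r>0$. Let $w$ range over $|w|\le r$, and put $\zeta=z+w/\sqrt{n\rho}$. Vectors of $\mathcal T_n=\mathbb C^n\oplus\mathbb C^n$ are written $(\sqrt p\,x,\sqrt q\,y)$. Their coordinates are indexed by $n$ positive and $n$ negative *sites*.

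The permutation $\sigma$ of $\Pi$ joins the positive site $a$ to the negative site $\sigma(a)$. Such a pair is a *link*, and we compare $x$ with $y$ along links. Let $H$ be the involution exchanging the two ends of every link. Let $W_n(w)$ be the space (1.1) with $\zeta$ in place of $z$. Then $\zeta$ is an eigenvalue exactly when $W_n(w)$ meets $\{x=y\}$ nontrivially.

Order the links uniformly at random. For $m<n$, the last $m+1$ links are *open* at stage $m$, and the others are *closed*. Let $\mathcal T_m$ be the space of vectors supported on open sites and summing to zero on each side. It has dimension $2m$. Operators on $\mathcal T_m$ are viewed as matrices that are indexed by the open sites and vanish on constants.

Each step $m\to m-1$ removes a plane, spanned by a positive unit vector $\alpha$ and by $\beta=H\alpha$. In the first step these are the constant vectors. In later steps they are the normalized projections on $\mathcal T_m$ of the basis vectors of the link $(a,b)$ being closed. Given the history $\mathcal F_m$, the sites $a$ and $b$ are independent and uniform, so
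$$\mathbb E\alpha=\mathbb E\beta=0,\qquad \mathbb E\alpha\alpha^*=E_+/m,\qquad \mathbb E\beta\beta^*=E_-/m.\tag{3.1}$$

A *state* is a holomorphic family of half-dimensional subspaces $W(w)$, all transversal to $W(0)^\perp$. Let $P(w)$ be the projection onto $W(w)$ along $W(0)^\perp$, and put
$$F(w)=P(w)-P(0),\qquad J=\partial F(0),\qquad R(w)=(P(w)-\Lambda)/\omega .$$
Thus $W(w)$ is the graph of $F(w):W(0)\to W(0)^\perp$. An omitted argument means $w=0$, except for $F$. From $P^2=P$ we get
$$R^2=I-\chi(ER+RE),\qquad \chi=\frac{p-q}{2\omega},\qquad \operatorname{tr}R=0.\tag{3.2}$$

**Lemma 3.1 (Closing).** *Let $\mathcal T=\mathcal T'\oplus\mathcal C$ be an orthogonal splitting invariant under $E$ and $H$, and let $E'$ be the projection on $\mathcal T'$. Put $\mathsf V=\mathcal C\cap\{x=y\}$ and $\mathsf U=\mathcal C\ominus\mathsf V$. Suppose that $T(w)=((H-R(w))_{\mathcal{CC}})^{-1}$ exists at $w$ and at $0$, and extend it by zero. Then*
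$$R'(w)=E'\big(R(w)+R(w)T(w)R(w)\big)E'$$
*is the matrix of a state $W'(w)$ on $\mathcal T'$. The map $E'$ induces bijections*
$$W(w)\cap\mathsf U^\perp\to W'(w),\qquad W(w)^\perp\cap\mathsf V^\perp\to W'(w)^\perp .$$
*Their inverses are the lifts $L(w)=(I+T(w)R(w))E'$ and $L^\dagger(w)^*$, where $L^\dagger(w)=E'(I+R(w)T(w))$.*

*Proof.* On $\mathcal C$, the operator $\Lambda+\omega H$ is the projection $E_{\mathsf V}$ on $\mathsf V$. Hence $P'(w)=\Lambda+\omega R'(w)$ is the Schur complement of $P(w)-E_{\mathsf V}$ with respect to $\mathcal C$.

If $v\in W(w)\cap\mathsf U^\perp$, then $(P(w)-E_{\mathsf V})v=E'v$. This has no component in $\mathcal C$, so $v=L(w)E'v$ and $P'(w)E'v=E'v$. If $v\in W(0)^\perp\cap\mathsf V^\perp$, then $(P(w)-E_{\mathsf V})v=0$, so $v=L(w)E'v$ and $P'(w)E'v=0$.

Both spaces have dimension at least $\frac12\dim\mathcal T'$, so equality holds. Thus $P'(w)$ is a projection whose kernel does not depend on $w$, and it is Hermitian at $w=0$. The second bijection follows in the same way from $v^*(P(w)-E_{\mathsf V})=0$. ∎

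Closings compose, as Schur complements do. The equality of dimensions also shows that $W(w)$ projects onto $\mathsf U$. Consequently the determinants of $W(w)\to\mathcal T/\{x=y\}$ and $W'(w)\to\mathcal T'/\{x=y\}$ differ by a nonvanishing holomorphic factor. Closing therefore preserves the eigenvalues and their multiplicities. Direct computation gives, with $\hat F=F(w)/\omega$,
$$\partial F'(w)=L^\dagger(w)\,\partial F(w)\,L(w),\qquad L(w)=(I+T(w)\hat F)L,\qquad L^\dagger(w)=L^*(I+\hat FT(w)).\tag{3.3}$$

Successive closings define the states $W_m(w)$. Let $\mathcal A_s$ be the event that all steps down to stage $s$ satisfy $\sup_w\|T(w)\|\le C_0$. The constant $C_0$ depends only on $c_0$ and is fixed in Section 4. At stage $m$, put
$$\theta=1-\frac1m\|R_{+-}\|_2^2,\qquad \Theta=\Big(\frac1m\sum_{i\in\epsilon,\,j\in\epsilon'}R_{ij}^2\Big)_{\epsilon,\epsilon'=\pm},\qquad \mathcal I=\frac1m\sum_{i\ne j}|R_{ij}|^4 .$$

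**Proposition 3.2 (Shape of the curve).** *Let $s\to\infty$ with $s=o(n)$. Then $\mathbb P(\mathcal A_s)\to1$. At stage $s$, the quantities*
$$\frac1s\sum_tR_{tt}^2,\quad \mathcal I,\quad \theta-\tfrac12,\quad \Theta,\quad \|J\|_2-1,\quad \|J\|_4,\quad \sup_w\|F(w)-wJ\|_2$$
*tend to zero in probability. For fixed $w$ and any $m\ge s$, the lifts from stage $s$ to stage $m$ satisfy $\|\mathbf L(w)\|_2^2+\|\mathbf L^\dagger(w)\|_2^2=O_{\mathbb P}(m)$.*

By a diagonal argument, the same holds when $n\to\infty$ first and $s\to\infty$ afterwards.

Label the last $s+1$ links in their order. This identifies $\mathcal T_s$ with a fixed space. Let $\mathbb U\simeq U(2s)$ be its unitary group for the form
$$\|v\|_\star^2=q\|x\|^2+p\|y\|^2 .$$
This form differs from the one used so far, which is $p\|x\|^2+q\|y\|^2$.

**Proposition 3.3 (Invariance).** *Fix $s\ge2$ and a finite set $\mathcal W$ of values of $w$. Consider a subsequence along which $p$ converges. Suppose that the law of $(W_s(w))_{w\in\mathcal W}$, restricted to some sub-event of $\mathcal A_s$, converges. Then the limit is dominated by a $\mathbb U$-invariant probability measure.*

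### 3.2. Proof of Theorem 1.1

By Proposition 3.2, there are $\eta_s\to0$ with the following property. For fixed $s$ and large $n$, with probability at least $1-\eta_s$, the event $\mathcal A_s$ holds and
$$|\operatorname{tr}_+R|/s+\big|\|J\|_2-1\big|+\|J\|_4+\sup_w\|F(w)-wJ\|_2\le\eta_s .$$
Such curves form a normal family. Along a subsequence, $p$ converges and the law of the curve, restricted to this event, converges to a measure $\nu_s$ of mass at least $1-\eta_s$.

Let $\bar\nu_s$ be the average of $\nu_s$ over $\mathbb U$. An invariant measure that dominates a finite-dimensional marginal of $\nu_s$ also dominates that of $\bar\nu_s$. So Proposition 3.3 shows that $\nu_s-\bar\nu_s$ has total variation at most $2\eta_s$.

In $\star$-orthogonal coordinates, $W(w)$ is the graph over $W(0)$ of $F^\star=K_2F(I+K_1F)^{-1}$, with bounded $K_1,K_2$. Put $J^\star=\partial F^\star(0)$. Then
$$\|J^\star\|_4+\sup_w\|F^\star-wJ^\star\|_2=O(\eta_s),\qquad \|J^\star\|_2=O(1).$$
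These bounds are $\mathbb U$-invariant, so they also hold under $\bar\nu_s$.

It remains to identify $\|J^\star\|_2$. We have $\|J\|_2^2=\operatorname{tr}(M_2J^\star M_1J^{\star*})$. Here the bounded matrices $M_1,M_2$ compare the two forms on $W(0)$ and on $\mathcal T_s/W(0)$. With $\Lambda_\star=\frac qpE_++\frac pqE_-$,
$$\operatorname{tr}M_1=\operatorname{tr}P\Lambda_\star,\qquad \operatorname{tr}M_2=\operatorname{tr}(I-P)\Lambda_\star^{-1}.$$
Under $\nu_s$, both traces equal $s(1+O(\eta_s))$. Under $\bar\nu_s$ and given $W(0)$, the law of $J^\star$ is biunitarily invariant. For Haar $U$, the variance of $\operatorname{tr}(QUMU^*)$ is at most $C\|Q\|_2^2\|M\|^2/s$. Hence, under $\bar\nu_s$,
$$\|J\|_2^2=\|J^\star\|_2^2\,\frac{\operatorname{tr}M_1\operatorname{tr}M_2}{s^2}+o_{\mathbb P}(1).$$
Since the two measures are close, $\|J^\star\|_2\to1$ in probability under $\bar\nu_s$ as $s\to\infty$.

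Rotating the curve by a Haar element of $\mathbb U$ amounts to replacing $\{x=y\}$ by the kernel of a Gaussian matrix $(\Gamma_0,\Gamma_1)$. So under $\bar\nu_s$ the intersection points are distributed as the zeros of $\det(\Gamma_0+\Gamma_1F^\star(w))$. Lemma 2.1 shows that they converge to $\mathrm{Gin}_\infty$ on $|w|<r$ as $s\to\infty$.

The intersection points depend continuously on the curve, except when it meets $\{x=y\}$ for all $w$. That exceptional set is $\bar\nu_s$-null, so its $\nu_s$-mass is at most $2\eta_s$. Letting $n$, then $s$, then $r$ tend to infinity proves (1.2). ∎

### 3.3. Proof of Theorem 1.2 and Example 1.5

The eigenvalues of $R_{++}$ are $\omega(t_i^2-|z|^2)/(pt_i^2+q|z|^2)$. The left side of (1.4) is strictly decreasing in $p$, and by (1.3) it changes sign on $(0,1)$. We may therefore choose $p_n\to p$ so that $\operatorname{tr}R_{++}=0$.

By transitivity, the diagonal of $R$ then vanishes. By (3.2), every row has squared norm $\theta$ on its own side and $1-\theta$ on the other side. Moreover
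$$\theta\to pq\int\frac{(t^2-|z|^2)^2}{(pt^2+q|z|^2)^2}\,\mathrm d\nu>0,\qquad 1-\theta\to\int\frac{t^2|z|^2}{(pt^2+q|z|^2)^2}\,\mathrm d\nu>0 .$$
This gives (C1) and (C2). Since $zR_{+-}$ is real and $z$ is not, (C3) holds.

The plane of constant vectors is invariant under $P$. It meets $W$ in the line spanned by $(\sqrt p\,a_0/z,\sqrt q\,b_0)$, where the row sums $a_0,b_0$ of $A,B$ are real. This gives (C4). Differentiating (1.4) identifies the limit of $\rho$ with $-p'(|z|^2)$.

For the global law, $p$ decreases from $1$ to $0$ across the ring, so $\rho/\pi$ is a probability density. Let $g_n(z)$ be the number of eigenvalues within distance $K/\sqrt n$ of $z$, divided by $\pi K^2$. Then $\int g_n\le1$. By (1.2), for almost every $z$ in the ring, $g_n(z)\to\rho/\pi$ in probability as $n\to\infty$ and then $K\to\infty$. Dominated convergence gives $\mathbb E\int(\rho/\pi-g_n)_+\to0$. Hence $g_n\to\rho/\pi$ in $L^1$, which implies the claim.

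In Example 1.5 we have $\Pi A\overset{\mathrm d}=A$, and we take $B=I$. The blocks $R_{\pm\pm}$ and their squares are analytic functions of the bounded matrices $AA^*$ and $A^*A$. They are approximated within $n^{-c'}$ by polynomials of degree $c\log n$. For small $c$, with probability tending to one, at most $n^{1/6}$ indices are fixed by a nontrivial reduced word of length at most $4c\log n$ in the $\Pi_i$. At the other indices, the diagonal entries of these polynomials take their free values. The verification above then applies outside these exceptional rows, which contain only $O(n^{1/6})$ entries of modulus larger than $1/2$. ∎

## 4. Proof of Proposition 3.2

### 4.1. Regular states

Fix an even integer $\ell\ge2/c_0$, and put $\kappa=1-c_0/2$ and $\varepsilon=m^{-3/(4\ell)}$. We will choose, in this order, a large integer $k$, a large $K$, a small $\eta$ and a small $\gamma$. Constants may depend on $c_0,r,k,K$. With $\mathsf S=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, define at stage $m$
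$$\delta_t=R_{tt},\qquad \bar\delta=\frac{\operatorname{tr}_+R}m,\qquad \Sigma=\sum_t\delta_t^\ell,\qquad \Phi=\frac1{m+1}\sum_{i\ne j}|R_{ij}|^k,$$
$$\Upsilon=(\theta^{-1}-2)^2+\|(I-\mathsf S\Theta)^{-1}-I\|_2^2 .$$
For an operator $G=(I-P)GP$, put $\tau(G)=\operatorname{tr}_+G=-\operatorname{tr}_-G$ and
$$\mathcal Q(G)=\|G\|_2^2+\frac{|\tau(G)|^2}{pq\,m\theta}.$$
Let $\mathcal E$ be the mean of $\mathcal Q(\partial F(w)-J)$ over $|w|=r$. By Parseval's identity, $\mathcal E$ is also the mean of $\mathcal Q(\partial F(w))-\mathcal Q(J)$, and
$$\sup_w\|F(w)-wJ\|_2\le r\sqrt{\mathcal E}.$$

The state is *regular* if
$$\Sigma\le m^{1/4},\quad |\bar\delta|\le\varepsilon^{3/2},\quad \Phi\le1,\quad \Upsilon\le K,\quad |\mathcal Q(J)-1|+\|J\|_4^4+\mathcal E\le\eta,$$
and if in addition $\Phi+\Upsilon\le\eta$ when $m\le\gamma n$. In a regular state, $\theta$ is bounded below, $\|F(w)\|_2$ is bounded, and $\|F(w)\|\le2r\eta^{1/4}$.

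*The first step.* At stage $n$,
$$\partial F(w)=-\frac{(I-P)E_+P}{z\sqrt{n\rho}}+O(1/n)$$
in operator norm. Both the squared Hilbert–Schmidt norm of $(I-P)E_+P$ and its $\tau$ equal $npq(1-\theta)$. The definition of $\rho$ thus gives $\mathcal Q(J)=1+o(1)$.

Let $u,v$ be the two unit vectors in (C4). For the first step,
$$pq\,|\det(H-R)_{\mathcal{CC}}|=\|Pu\|^2\|(I-P)v\|^2+|u^*Pv|^2\ge c_0^4 .$$
So this step changes $R$ by a matrix of bounded rank and norm. It changes $\partial F$ by $O(n^{-1/2})$ in trace norm. By (C3), $\operatorname{Re}\Theta_{+-}\le1-\theta-2c_0+o(1)$, while $|\Theta_{\pm\pm}|\le\theta+o(1)$. Hence $\det(I-\mathsf S\Theta)\ge c_0^2$. At stage $n-1$ we therefore have
$$\begin{gathered}\Sigma=o(m^{1/4}),\qquad \bar\delta=o(\varepsilon^{3/2}),\qquad \Phi\le2(1-c_0)^{k-2}+o(1),\\ \Upsilon\le C(c_0),\qquad |\mathcal Q(J)-1|+\|J\|_4^4+\mathcal E=o(1).\end{gathered}\tag{4.1}$$

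*The later steps.* From now on the state is regular and $\mathbb E$ is conditional on $\mathcal F_m$. Write $X_{\alpha\beta}=\alpha^*X\beta$, and write $H$ for $\alpha\beta^*+\beta\alpha^*$. By (3.1), for $\mathcal F_m$-measurable $X$,
$$\mathbb E|X_{\alpha\beta}|^2\le\frac{\|X\|_2^2}{m^2},\qquad \mathbb E|X_{\alpha\alpha}|^2\le\frac{\|X\|_2^2}m,\qquad \mathbb E|X_{\alpha\alpha}|\le\frac{\|X\|_1}m.\tag{4.2}$$
In the basis $(\alpha,\beta)$,
$$T=\frac1{|1-R_{\alpha\beta}|^2-R_{\alpha\alpha}R_{\beta\beta}}\begin{pmatrix}R_{\beta\beta}&1-R_{\alpha\beta}\\1-R_{\beta\alpha}&R_{\alpha\alpha}\end{pmatrix},\tag{4.3}$$
and $T(w)$ has the analogous form.

Call the step *good* if $|R_{\alpha\beta}|\le\kappa$ and $|R_{\alpha\alpha}R_{\beta\beta}|\le(1-\kappa)^2/2$. For small $\eta$, good steps satisfy $\|T(w)\|\le C_0$. We fix $C_0=C_0(c_0)$ so that this bound also covers the first step. On a bad step we set $T(w)=0$. The symbol $\Delta$ denotes the change of a quantity during a good step, and is zero on a bad step.

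Put
$$\xi_+=|R_{\beta\beta}|+|F_{\beta\beta}|+|R_{\alpha\beta}|+|F_{\alpha\beta}|+|F_{\beta\alpha}|,$$
define $\xi_-$ by exchanging $\alpha$ and $\beta$, and let $\xi=\xi_++\xi_-$. Then
$$\mathbb E[\xi_+^2\mid a]+\mathbb E[\xi_-^2\mid b]\le C\varepsilon^2,\quad T(w)=H+O(\xi),\quad T(w)_{\alpha\alpha}=O(\xi_+),\quad T(w)_{\beta\beta}=O(\xi_-).\tag{4.4}$$
On a bad step, both $\xi_\pm$ are bounded below. The error terms in what follows therefore absorb the omission of bad steps.

### 4.2. Evolution of the matrix $R$

**Lemma 4.1.** *The increments of $\theta$, $\Theta$ and $\bar\delta$ are $O(1/m)$, and*
$$\mathbb E\Delta\theta=\frac{\theta(1-2\theta)+O(\varepsilon)}m,\qquad \mathbb E\Delta\Theta=\frac{\Theta\mathsf S\Theta-\Theta+O(\varepsilon)}m,\qquad \mathbb E\Delta\bar\delta=\frac{(1-2\theta)\bar\delta+O(\varepsilon^2)}m,$$
$$\mathbb E\Delta\Phi\le-\frac\Phi{2m}+\frac{C\varepsilon}m,\qquad \mathbb E\Delta\Sigma\le(-1+C\mathcal I^{2/\ell})\frac\Sigma m+C\varepsilon^{\ell+1/2}.$$

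*Proof.* The matrix $R'-R$ has bounded rank and norm, which gives the first claim. Let $\tilde R=R+RTR$. For a surviving positive site $i$, the projection $E'$ sends $e_i$ to $e_i+e_a/m$ modulo constants, and similarly on the negative side. So, for surviving $i,j$,
$$R'_{ij}=R_{ij}+Y_{ij}+(Y^*)_{ij}+\mathrm{Err}_{ij},\qquad Y=R\alpha\beta^*R,\tag{4.5}$$
where $\mathrm{Err}$ has bounded rank and norm $O(\xi+m^{-1/2})$. Deleting the rows and columns $a,b$ of $Y$ causes an error of the same kind.

*The quantities $\Theta$ and $\theta$.* Square (4.5) and sum over a block. On average:

- the errors contribute $O(\varepsilon)$;
- the deleted rows and columns of $R$ contribute $-2\Theta+O(1/m)$;
- the terms linear in $Y$ contribute zero;
- the squares of $Y$ and $Y^*$ contribute $\Theta\mathsf S\Theta+O(1/m)$, by independence of $a$ and $b$;
- their product contributes $O(m^{-1/2})$, by (4.2).

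Hence $\mathbb E\Delta(m\Theta)=-2\Theta+\Theta\mathsf S\Theta+O(\varepsilon)$. The same computation applies to $|R_{ij}|^2$. By (3.2), the corresponding block averages form the matrix $\left(\begin{smallmatrix}\theta&1-\theta\\1-\theta&\theta\end{smallmatrix}\right)+O(\bar\delta)$. This gives the drift of $\theta$, and also
$$\operatorname{tr}_\pm(RER)=\pm m(2\theta-1)+O(m\bar\delta).\tag{4.6}$$

*The quantity $\bar\delta$.* We have $\operatorname{tr}ER=2m\bar\delta$ and $T=H+HRH+O(\|R_{\mathcal{CC}}\|^2)$. Therefore
$$\Delta\operatorname{tr}ER=-R_{\alpha\alpha}+R_{\beta\beta}+\operatorname{tr}\big((H+HRH)RER\big)+O(\|R_{\mathcal{CC}}\|^2).$$
Now $\mathbb ER_{\alpha\alpha}=\bar\delta=-\mathbb ER_{\beta\beta}$. By (4.2) and (4.6), the mean is $-2\bar\delta+2(1-2\theta)\bar\delta+O(\varepsilon^2)$, as required.

*The quantity $\Phi$.* The matrix $(|R_{ij}|^2)$ has bounded row and column sums, hence bounded norm. So $\mathrm{Err}$ changes $\sum|R'_{ij}|^k$ by $O(\xi+m^{-1/2})$. For bounded complex numbers,
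$$|x+y+y'|^k\le|x|^k+|y|^k+|y'|^k+k|x|^{k-2}\operatorname{Re}\bar x(y+y')+C|x|(|y|^2+|y'|^2)+C|yy'|(|y|+|y'|).$$
Apply this with $x=R_{ij}$, $y=Y_{ij}$ and $y'=(Y^*)_{ij}$.

The linear term has mean $O(\varepsilon)$, coming only from the deleted rows and columns and from bad steps. The last two terms have mean $O(m^{-1/2})$, because
$$\sum_{ij}|R_{ij}|\le Cm^{3/2},\qquad \mathbb E|Y_{ij}|^2\le Cm^{-2},\qquad \mathbb E\sum_i|(R\alpha)_i|^2|(R\beta)_i|\le Cm^{-1/2}.$$
Let $\Phi_t=\sum_{j\ne t}|R_{tj}|^k$, so that $\mathbb E\Phi_a+\mathbb E\Phi_b=\Phi$. The terms $|y|^k+|y'|^k$ contribute at most $2\,\mathbb E\Phi_a\,\mathbb E\Phi_b+C/m\le\Phi^2/2+C/m$. The deletion of $a$ and $b$ contributes $-2\Phi+O(\varepsilon)$. Thus
$$\mathbb E\Delta\Phi\le\frac{-\Phi+\Phi^2/2+C\varepsilon}m,$$
and we conclude since $\Phi\le1$.

*The quantity $\Sigma$.* Let $g_t=|(R\alpha)_t|^2$ and $g_t'=|(R\beta)_t|^2$. Let $x_t$ be the change of $\delta_t$ if $t$ survives, and zero otherwise. By (4.3), for surviving $t$,
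$$x_t=2\operatorname{Re}Y_{tt}+R_{\beta\beta}g_t+R_{\alpha\alpha}g'_t+O\big((|R_{\alpha\beta}|+|\delta_a\delta_b|)(g_t+g_t')\big)+O\Big(\frac{\sqrt{g_t+g_t'}}m+\frac1{m^2}\Big).$$
Put $\tilde\delta_t=|\delta_t|+\sum_u|R_{tu}|^2|\delta_u|$, so that $\sum_t\tilde\delta_t^\ell\le C\Sigma$. Using (3.1) and $|\bar\delta|\le\varepsilon^{3/2}$, we get
$$|\mathbb Ex_t|\le\frac Cm\big(\varepsilon^{3/2}+\varepsilon\tilde\delta_t\big).$$
The event $t\in\{a,b\}$ also costs no more than this bound. Since $\Sigma/m\le\varepsilon^\ell$, Hölder's inequality gives $|\sum_t\delta_t^{\ell-1}\mathbb Ex_t|\le C\varepsilon^{\ell+1/2}$.

For the higher-order terms, write $|x_t|\le C(|\delta_b|g_t+|\delta_a|g'_t+x_t^\circ)$, where $\mathbb E\sum_t(x^\circ_t)^2\le C/m$. Independence of $a$ and $b$, and Hölder's inequality applied with the bounded numbers $\sum_{u\ne t}|R_{tu}|^4$, give
$$\mathbb E\sum_t\big(\delta_t^{\ell-2}x_t^2+x_t^\ell\big)\le C\mathcal I^{2/\ell}\,\frac\Sigma m+\frac Cm .$$
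Finally, deleting $a$ and $b$ contributes $-\Sigma/m+O(\varepsilon^{\ell+1})$. Taylor's formula concludes, since $1/m\le\varepsilon^{\ell+1/2}$. ∎

### 4.3. Evolution of the curve

Put $Y_+=(\alpha,R\alpha)$ and $Y_-=(\beta,R\beta)$. A *step matrix* is a random matrix
$$\mathsf D=\sum_{\epsilon,\epsilon'=\pm}Y_\epsilon M_{\epsilon\epsilon'}Y_{\epsilon'}^*,$$
where the $2\times2$ matrices $M_{++},M_{--}$ are $O(\xi_+),O(\xi_-)$, and $M_{+-},M_{-+}$ are deterministic and bounded up to errors $O(\xi)$. Its *main part* $\mathsf D^0$ is obtained by dropping all error terms.

By (4.4), $T(w)$ and its adjoint are step matrices. By (3.2) and (4.3), so is
$$\mathsf D:=LL^*-I=TR+RT+T(R^2-I)T,\qquad\text{with}\quad\mathsf D^0=HR+RH .$$
We set $\mathsf D=0$ on a bad step.

**Lemma 4.2.** *Let $Z=\operatorname{tr}(X_1\mathsf D_1\cdots X_j\mathsf D_j)$, where $j$ is bounded, the $\mathsf D_i$ are step matrices, and the $X_i$ are $\mathcal F_m$-measurable with $\|X_i\|_2\le1$. Then $\mathbb E|Z|^2\le C\varepsilon^2/m$. If $j\ge3$, or if $\|X_i\|_1\le1$ for some $i$, then $|\mathbb EZ|\le C\varepsilon/m$. If $j=2$, then $\mathbb EZ=\mathbb E\operatorname{tr}(X_1\mathsf D_1^0X_2\mathsf D_2^0)+O(\varepsilon/m)$.*

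*Proof.* Expand $Z$ into cyclic products of the blocks $M$ and of the factors $Y_\epsilon^*X_iY_{\epsilon'}$. Call such a factor *mixed* if $\epsilon\ne\epsilon'$, and *pure* otherwise. All factors are bounded. By (4.2), a mixed factor has $L^2$ norm $O(1/m)$, and a pure one has $L^2$ norm $O(m^{-1/2})$. Pure factors of opposite signs are independent.

If all the factors of a term are pure of the same sign, say $+$, then the term contains $M_{++}=O(\xi_+)$. By (4.4), this gains a factor $\varepsilon$ conditionally on $a$. The second moment bound follows.

For $j=1$ the main part has mean zero. The errors are $O(\varepsilon\|X_1\|_1/m)$ by (4.2).

For $j\ge2$, a term with a mixed factor has mean $O(m^{-3/2})$. A term whose factors are all pure of one sign has mean $O(\varepsilon/m)$. If pure factors of both signs occur and $j\ge3$, then one sign occurs twice, and the mean is $O(m^{-3/2})$.

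In the remaining case, $j=2$ and the two factors are pure of opposite signs. The errors in $M$ contribute $O(\varepsilon/m)$. The main part factorizes, and is at most $Cm^{-2}\|X_1\|_1\|X_2\|_1$. This is $O(m^{-3/2})$ if one of the trace norms is bounded. ∎

**Lemma 4.3.** *For $G=\partial F(w)$, we have $\mathbb E\Delta\mathcal Q(G)=O(\varepsilon\|G\|_2^2/m)$. Moreover,*
$$\mathbb E(\Delta\mathcal Q(J))^2\le\frac{C\varepsilon}m,\qquad \mathbb E\Delta\|J\|_4^4\le\frac{C\varepsilon}m,\qquad \mathbb E\Delta\frac{|\tau(J)|^2}{m\theta}=-\frac{2|\tau(J)|^2}{m^2}+O\Big(\frac\varepsilon m\Big).$$
*If $Q\ge0$ is $\mathcal F_m$-measurable, then $\mathbb E[\mathbf 1_{\rm good}\operatorname{tr}L(w)^*QL(w)]\le(1+C\varepsilon/m)\operatorname{tr}Q$. The same holds with $L^\dagger(w)^*$ in place of $L(w)$.*

*Proof.* By homogeneity, assume $\|G\|_2=1$. Write $\tau=\tau(G)$, so that $|\tau|\le\sqrt m$. By (3.3),
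$$G'=L^*\tilde GL,\qquad \tilde G=(I+\hat FT(w))\,G\,(I+T(w)\hat F).$$
Expand $\|G'\|_2^2=\operatorname{tr}\tilde G(I+\mathsf D)\tilde G^*(I+\mathsf D)$. A product of two Hilbert–Schmidt factors has bounded trace norm. So Lemma 4.2 shows that every nonconstant term has mean $O(\varepsilon/m)$, except $\operatorname{tr}(G\mathsf DG^*\mathsf D)$.

The same expansion, in which no exceptional term occurs, proves the claims on $\|J\|_4^4$ and on $Q$. Lemma 4.2 also gives $\mathbb E(\Delta\|J\|_2^2)^2\le C\varepsilon^2/m$.

For the exceptional term, (3.1) and (4.2) give
$$\mathbb E\operatorname{tr}(X_1HX_2H)=\frac{\operatorname{tr}_+X_1\operatorname{tr}_-X_2+\operatorname{tr}_-X_1\operatorname{tr}_+X_2+O(\|X_1\|_2\|X_2\|_2)}{m^2}.$$
Since $PG=0$ and $GP=G$, the pairs $(\operatorname{tr}_+,\operatorname{tr}_-)$ of $G$, $RG$, $GR$ and $RGR$ are respectively
$$(\tau,-\tau),\qquad (-p\tau,q\tau)/\omega,\qquad (q\tau,-p\tau)/\omega,\qquad (-\tau,\tau).$$
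Adding the four terms of $\operatorname{tr}(G\mathsf D^0G^*\mathsf D^0)$, we obtain
$$\mathbb E\Delta\|G\|_2^2=\Big(\frac{2(p^2+q^2)}{pq}+4\Big)\frac{|\tau|^2}{m^2}+O\Big(\frac\varepsilon m\Big)=\frac{2|\tau|^2}{pq\,m^2}+O\Big(\frac\varepsilon m\Big).\tag{4.7}$$

Next, $2\tau(G')=\operatorname{tr}(\tilde G\,LEL^*)$, where
$$LEL^*=E+TRE+ERT+T(RER+E)T .$$
By (3.1), the first two moments of $\|\tilde G-G\|_1$ are $O(1/m)$, so we may replace $\tilde G$ by $G$. By (4.2) and (4.4), replacing $T$ by $H$ changes the mean by $O(\varepsilon m^{-1/2})$. Then (4.6) gives
$$\mathbb E\Delta\tau=-\frac{2\theta\tau}m+O(\varepsilon m^{-1/2}),\qquad \mathbb E|\Delta\tau|^2\le\frac Cm .$$
By Lemma 4.1, $\Delta(m\theta)$ is bounded and has mean $-2\theta^2+O(\varepsilon)$. Taylor's formula yields
$$\mathbb E\Delta\frac{|\tau|^2}{m\theta}=\frac{(-4+2)|\tau|^2}{m^2}+O\Big(\frac\varepsilon m\Big),$$
and the second moment of this increment is $O(m^{-2})$. The main term, divided by $pq$, cancels that of (4.7). ∎

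### 4.4. Conclusion

Stop the process at the first irregular state or bad step, or at stage $s$. Suppose that a quantity $V\ge0$ satisfies
$$\mathbb E\Delta V\le-\frac{cV}m+\frac{C\varepsilon^{1/2}}m$$
at regular states, for some $c\ge0$. Set $V$ to zero after a bad step. It is then a supermartingale, up to errors whose sum over $m\ge s$ is $o(1)$. Hence
$$\mathbb P(\max V\ge\lambda)\le\frac{V_{n-1}+o(1)}\lambda .$$
If $c>0$, then on the event that the process is still running we also have
$$\mathbb EV_m\le C(m/n)^cV_{n-1}+o(1),\qquad \sum_m\frac{\mathbb EV_m}m\le\frac{V_{n-1}}c+o(1).$$

This applies to $\Phi$ with $c=1/2$. It applies to $\Upsilon$ with $c=2$, because by Lemma 4.1 both $\theta^{-1}-2$ and $(I-\mathsf S\Theta)^{-1}-I$ have drift $-1/m$ times themselves, up to $O(\varepsilon/m)$.

The conditional probability of a bad step is at most $2\kappa^{-k}\Phi/m+Cm^{-3/2}$. By (4.1), the probability of stopping at a bad step or at $\Phi>1$ is therefore at most
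$$C(c_0)\Big(\frac{1-c_0}\kappa\Big)^k+o(1).$$
Choose $k$ to make this small. Then choose $K$ to make the event $\Upsilon>K$ unlikely.

Hölder's inequality gives $\mathcal I\le C\Phi^{2/(k-2)}$. So we may choose $\eta$ small enough that $\Phi+\Upsilon\le\eta$ implies $C\mathcal I^{2/\ell}\le1/2$ in Lemma 4.1, and also $|1-2\theta|\le1/\ell$. Then choose $\gamma$ small enough that the condition $\Phi+\Upsilon\le\eta$ is unlikely to fail for some $m\le\gamma n$.

With these choices, $\Sigma m^{-1/4}$ and $\bar\delta^2\varepsilon^{-3}$ satisfy the drift inequality with $c=0$ when $m\le\gamma n$. For larger $m$ they grow at rate at most $C/m$. We compensate for this by multiplying them by $\max(1,m/\gamma n)^{C'}$, with $C'$ large. Their initial values are $o(1)$, so the conditions on $\Sigma$ and $\bar\delta$ fail with probability $o(1)$. By Lemma 4.3, the same argument applies to $(\mathcal Q(J)-1)^2$, $\|J\|_4^4$ and $\mathcal E$.

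Thus the process reaches stage $s$ in a regular state with probability arbitrarily close to one, and $\eta$ is arbitrarily small. The quantity $|\tau(J)|^2/(m\theta)$ satisfies the drift inequality with some $c>0$. It is therefore $o_{\mathbb P}(1)$ at stage $s$, and $\|J\|_2\to1$. Iterating the last claim of Lemma 4.3 from $Q=I$ bounds the lifts. ∎

## 5. Approximate eigenvectors are Gaussian

In this section, $P$ and $R$ refer to stage $N=\lfloor\sqrt n\rfloor$, and $P^\perp=I-P$ on $\mathcal T_N$. For $V\in\mathcal T_N$, write
$$PV=(\sqrt p\,x,\sqrt q\,y),\qquad P^\perp V=(\sqrt q\,x',-\sqrt p\,y').$$
Attach to each site a point of $\mathbb C^2$: $Z_a(V)=(x_a,x'_a)$ on the positive side, and $Z_b(V)=(y_b,y_b')$ on the negative side. The *residual* is $XV=(Z_a-Z_{\sigma(a)})_a$. It is small when $PV$ and $P^\perp V$ are approximate right and left eigenvectors.

**Proposition 5.1.** *Let $V^0\in\mathcal T_N$ be any random vector with $\|V^0\|^2=O_{\mathbb P}(N)$ and $\|XV^0\|^2=o_{\mathbb P}(N)$. Then every limit in law of the empirical measure of the $Z_a(V^0)$ is almost surely the law of two independent centered circular Gaussian variables, possibly degenerate.*

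The proof uses two sources of noise with small residuals.

**Lemma 5.2.** *Let $\mathbf L$ be the lift from stage $N'=\lfloor\sqrt N\rfloor$ to stage $N$ at $w=0$. Let $\Xi=\mathbf Lg$, with $g$ standard Gaussian in $\mathcal T_{N'}$. Then $\mathbb E_g\|\Xi\|^2=O_{\mathbb P}(N)$ and $\mathbb E_g\|X\Xi\|^2=O(N')$. With probability tending to one, the covariance of $(Z_a(\Xi),Z_{a'}(\Xi))$ is $I_4+o(1)$ for all but $o(N^2)$ pairs $(a,a')$.*

*Proof.* The first bound is part of Proposition 3.2. By Lemma 3.1, $X\Xi$ vanishes on closed links and has norm $O(\|g\|)$. On a closed link, $Z_a$ is a fixed unitary transform of $(\Xi_a,\Xi_{\sigma(a)})$.

The last two links closed form a uniform pair among the closed links. Let $\mathcal C$ be the four-dimensional space removed with them. At stage $N'+2$, Proposition 3.2 gives $R_{\mathcal{CC}}=o_{\mathbb P}(1)$. By (3.2), the covariance of the $\mathcal C$-component of $\Xi$ is
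$$T\big((R^2)_{\mathcal{CC}}-(R_{\mathcal{CC}})^2\big)T=I+o_{\mathbb P}(1).$$
The space $\mathcal C$ has an almost orthonormal basis made of the four basis vectors, each minus the average over the open sites of its side. This proves the claim for $Z_a-\bar Z$, where $\bar Z$ is the average over the open links.

Since $\sum_aZ_a=0$, the average of all the $Z_a-\bar Z$ is $-\bar Z$. The Cauchy–Schwarz inequality over the exceptional pairs gives $\mathbb E_g|\bar Z|^2\le o(1)\big(O_{\mathbb P}(1)+\mathbb E_g|\bar Z|^2\big)$. So $\bar Z$ is negligible. ∎

**Lemma 5.3.** *Suppose that $\operatorname{tr}_+P=N(p+o(1))$, and fix $\eta\in(0,1)$. For all but an exponentially small fraction of the matchings of the open sites, $\log\det(X^*X+\eta^2)\le C\eta N$.*

*Proof.* The determinant factors over $W$ and $W^\perp$, which play symmetric roles. Let $\Omega$ be the unit exterior product of a basis of $W$. The first factor equals $\langle\Omega,\wedge^N(\mathcal M\otimes I)\Omega\rangle$, where the two sides are identified by $\sigma$ and
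$$\mathcal M=\eta^2I+\begin{pmatrix}1/p&-1/\omega\\-1/\omega&1/q\end{pmatrix}.$$

The exterior powers of the standard representation of the symmetric group are irreducible and pairwise inequivalent [FH]. By Schur's lemma, the mean of $\wedge^N(\mathcal M\otimes I)$ over $\sigma$ is scalar on each space $\wedge^j\mathcal T_N^+\otimes\wedge^{N-j}\mathcal T_N^-$. The scalar is $c_j/\binom Nj^2$, where $c_j$ is the coefficient of $\lambda^j\lambda'^{N-j}$ in $\det(I+\operatorname{diag}(\lambda,\lambda')\mathcal M)^N$.

Put $x=j/N$, and evaluate at $\lambda=px/\eta$ and $\lambda'=q(1-x)/\eta$. This gives
$$c_j\le(1+C\eta)^N(px)^{-j}(q(1-x))^{-(N-j)} .$$
The squared norm $w_j$ of the $j$-th component of $\Omega$ is the coefficient of $\lambda^j$ in $\det(I+(\lambda-1)PE_+P)$. The arithmetic–geometric mean inequality gives
$$w_j\le e^{o(N)}(p/x)^j\big(q/(1-x)\big)^{N-j}.$$
Since $x^{-j}(1-x)^{-(N-j)}\le(N+1)\binom Nj$, the mean of the first factor is at most $e^{o(N)}(1+C\eta)^N$. Markov's inequality concludes. ∎

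*Proof of Proposition 5.1.* Discarding an event of arbitrarily small probability, we may replace the $O_{\mathbb P}(N)$ bounds by $O(N)$. Let $\mu$ be in the support of the resulting limit law.

Along a subsequence, we can fix a history $\mathcal F_N$ and a set $\mathcal P$ of at least $(N+1)!/N$ matchings. For each $\sigma\in\mathcal P$ we can also fix a vector $V^0$ and a lift $\mathbf L$. We choose them so that, uniformly on $\mathcal P$:

- the empirical measure of the $Z_a(V^0)$ tends to $\mu$, and $\|XV^0\|^2=o(N)$;
- the conclusions of Proposition 3.2 at stage $N$, and those of Lemma 5.2, hold.

Let $\gamma_t$ be the circular Gaussian law on $\mathbb C^2$ with covariance $tI$, and put $\mu_t=\mu*\gamma_t$.

*Step 1: a vector of large entropy.* Fix $r_2\ll r_1\ll\eta\ll1$, and remove from $\mathcal P$ the exceptions of Lemma 5.3. Let $\sigma$ be uniform on $\mathcal P$. Given $\sigma$, let $\Xi'$ be independent of $\Xi$ and uniform on the ellipsoid
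$$\|X\Xi'\|^2+\eta^2\|\Xi'\|^2\le2Nr_1^2 .$$
Set $V=V^0+\Xi+\Xi'$. The volume of the ellipsoid gives
$$\mathsf h(V\mid\sigma)\ge2N\log(\pi er_1^2)-C\eta N-o(N).\tag{5.1}$$

Round the values $Z_t(V)$ to the lattice $r_2\mathbb Z^4$. Let $N_l$ be the number of negative sites with rounded value $l$. Given $V$, the list of rounded values of the $Z_{\sigma(a)}$ determines $\sigma$ up to $\prod_lN_l!$ choices. This list differs from the rounded $Z_a$ by lattice vectors of mean square at most $2(r_1+Cr_2)^2+o(1)$. The Gaussian maximum entropy bound therefore gives
$$\mathsf H(\sigma\mid V)\le\mathbb E\log\prod_lN_l!+2N\log\big(\pi e(r_1+Cr_2)^2\big)-4N\log r_2+o(N).\tag{5.2}$$

Condition on $\sigma$ and $\Xi'$. By Lemma 5.2 and Chebyshev's inequality, the empirical measure of the $Z_t(V)$ on either side is asymptotic to $\hat\mu*\gamma_1$. Here $\hat\mu$, the empirical measure for $V^0+\Xi'$, has bounded second moment and is close to $\mu$ when $r_1/\eta$ is small. Rounding a random vector gives $\mathsf H\ge\mathsf h-4\log r_2$. The map $\hat\mu\mapsto\mathsf h(\hat\mu*\gamma_1)$ is continuous on laws with bounded second moment. By Stirling's formula and Fatou's lemma,
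$$\liminf\frac1N\,\mathbb E\log\frac{(N+1)!}{\prod_lN_l!}\ge\mathsf h(\mu_1)-4\log r_2-o_{r_1/\eta}(1).\tag{5.3}$$

Insert (5.1)–(5.3) in the identity
$$\mathsf h(V)=\mathsf h(V\mid\sigma)+\mathsf H(\sigma)-\mathsf H(\sigma\mid V),$$
where $\mathsf H(\sigma)=\log(N+1)!-o(N)$. Let $\eta$, $r_1/\eta$ and $r_2/r_1$ tend to zero slowly with $N$. We obtain random vectors $V$ whose empirical measures on both sides tend to $\mu_1$, and such that
$$\mathbb E\|V\|^2\le CN,\qquad \mathsf h(V)\ge N\mathsf h(\mu_1)-o(N).\tag{5.4}$$

*Step 2: heat flow.* For $t>1$, let $V_t=V+\sqrt{t-1}\,G$, with $G$ an independent standard Gaussian vector in $\mathcal T_N$. The diagonal of $R$ tends to zero in mean square. So the averaged law of the $Z_i(V_t)$ on each side tends to $\mu_t$.

Let $f=(f_1,f_2):\mathbb C^2\to\mathbb C^2$ be smooth and compactly supported. Put $p_i=p$ or $q$ according to the sign $\pm$ of the site $i$, and define
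$$(\vec f_1)_i=\sqrt{p_i}\,f_1(Z_i),\qquad (\vec f_2)_i=\pm\sqrt{1-p_i}\,f_2(Z_i).$$
The vector field $\mathsf f=P\vec f_1+P^\perp\vec f_2$ has real divergence
$$\sum_i\big(P_{ii}\operatorname{div}_1f_1+P^\perp_{ii}\operatorname{div}_2f_2\big)(Z_i),$$
where $\operatorname{div}_1,\operatorname{div}_2$ refer to the two complex coordinates. Integration by parts bounds the Fisher information from below:
$$\mathsf I(V_t)\ge-2\,\mathbb E\operatorname{div}\mathsf f-\mathbb E\|\mathsf f\|^2 .$$
Consequently
$$\liminf\frac{\mathsf I(V_t)}N\ge\int(-2\operatorname{div}f-|f|^2)\,\mathrm d\mu_t+\mathcal D_t(f),$$
where
$$\mathcal D_t(f)=\liminf\frac1N\,\mathbb E\big(\|P^\perp\vec f_1\|^2+\|P\vec f_2\|^2\big).$$
The functional $\sqrt{\mathcal D_t}$ is Lipschitz on $L^2(\mu_t)$, so it extends to that space. Let $f$ tend to the score $f^t$ of $\mu_t$, the gradient of the logarithm of its density. We get
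$$\liminf\frac{\mathsf I(V_t)}N\ge\mathsf I(\mu_t)+\mathcal D_t(f^t).$$

By de Bruijn's identity, $\partial_t\mathsf h=\mathsf I/4$ for both $V_t$ and $\mu_t$. Moreover
$$\mathsf h(V_t)\le2N\log(\pi e(t+C)),\qquad \mathsf h(\mu_t)\ge2\log(\pi et).$$
With (5.4) and Fatou's lemma, this shows that the nonnegative function $\liminf\mathsf I(V_t)/N-\mathsf I(\mu_t)$ has integral zero over $(1,\infty)$. Hence $\mathcal D_t(f^t)=0$ for some $t>1$.

*Step 3: the equality case.* Given $V$, decompose $\vec f_1$ and $\vec f_2$ into their mean, their first Wiener chaos in $G$, and a remainder. These three parts are orthogonal.

For $i\ne j$, the covariance between $Z_i(G)$ and $Z_j(G)$ is $O(|R_{ij}|+1/N)$. By Gaussian interpolation, the covariance of the remainders at $i$ and $j$ is $O(|R_{ij}|^2+N^{-2})$. Since $\sum_{i\ne j}|R_{ij}|^3\le CN\sqrt{\mathcal I}=o(N)$, only the diagonal terms matter. Thus $\mathcal D_t(f)$ is at least a constant times
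$$\int\operatorname{dist}^2_{L^2(\gamma_{t-1})}\big(f(Z+\cdot),\ \text{real affine maps}\big)\,\mathrm d\mu_1(Z).$$
This inequality extends to $L^2(\mu_t)$. So $f^t$ is affine.

Write $f^t_1(\psi,\phi)=b_0+b_1\psi+b_2\bar\psi+b_3\phi+b_4\bar\phi$, and approximate it by smooth cutoffs. The first chaos splits into four orthogonal parts. Put $D=\sqrt{p/q}\,E_+-\sqrt{q/p}\,E_-$. The parts with coefficients $b_2,b_3,b_4$ contribute $(t-1)|b_j|^2$ times, respectively,
$$\operatorname{tr}P^\perp\bar P=2pqN+o(N),\qquad \operatorname{tr}(P^\perp D)^2=\theta N+o(N),\qquad \operatorname{tr}P^\perp D\overline{P^\perp}D=2pqN+o(N).$$
Here we used that $\Theta\to0$ and that the diagonal of $R$ tends to zero. Since $\theta\to1/2$, we get $b_2=b_3=b_4=0$. Symmetrically, $f^t_2$ is a complex affine function of $\phi$ alone.

So $\mu_t$ is a product of two circular Gaussian laws, up to a translation. It is centered because vectors of $\mathcal T_N$ sum to zero on each side. Dividing characteristic functions shows that $\mu$ has the same form. ∎

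## 6. Proof of Proposition 3.3

Fix a large integer $M$. We let $n\to\infty$ first, along subsequences, and then $M\to\infty$. Call *ports* the last $s+1$ links, and *auxiliary* the $M+1$ links before them. All of them are open at stage $m=M+s+1$.

Let $\mathcal T^\circ$ be the space of vectors supported on auxiliary sites and summing to zero on each side. Write $\mathcal T_m=\mathcal T^\circ\oplus\mathcal K$, so that $\mathcal T_s\subset\mathcal K$. We use the coordinates
$$j=x-y,\qquad h=qx+py,\qquad\text{in which}\quad\|v\|_\star^2=\|h\|^2+pq\|j\|^2 .$$
Let $\mathbb H\simeq U(s)\times U(s)$ be the subgroup of $\mathbb U$ acting separately on $j$ and on $h$.

*Step 1: a perturbed closing.* On $\mathcal A_s$, the space $W_s(w)$ consists of the $\mathcal T_s$-components of the vectors $V\in W_m(w)$ that satisfy two conditions:

- $j$ sums to zero over the ports;
- the $\mathcal T^\circ$-component of $V$ lies in $\mathsf V^\circ=\mathcal T^\circ\cap\{x=y\}$.

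Replace $\mathsf V^\circ$ by an independent subspace $\tilde{\mathsf V}$, uniform in a small ball around it in the Grassmannian. Call the result $\tilde W(w)$. We give it a cemetery value if the state at stage $m$ is undefined or if its dimension is not $s$.

On $\mathcal A_s$, the inverses involved in the $M+1$ closings are bounded in terms of $M$. So $\tilde W(w)$ is within $1/M$ of $W_s(w)$ if the ball is small enough. Moreover, $\tilde W$ is defined without using the matching of the port sites. Its law is therefore invariant under permutations of the labels of the positive port sites.

*Step 2: closing the ports first.* Starting from stage $N$, close all the links except the auxiliary ones. This gives a state $W^\circ(w)$ on $\mathcal T^\circ$, distributed as the state at stage $M$. Denote its data by $P^\circ(w)$ and $F^\circ(w)$, and its lifts to stage $N$ by $\mathbf L(w)$ and $\mathbf L^\dagger(w)$.

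Let $\mathcal B$ be the event that, for $w\in\mathcal W\cup\{0\}$, these objects are defined and
$$\|F^\circ(w)\|\le1,\qquad \|\mathbf L(w)\|_2^2+\|\mathbf L^\dagger(w)\|_2^2\le MN.$$
This event does not depend on which closed links are the ports. By Proposition 3.2, its probability is $1-o_M(1)$.

For $t\in\mathcal T^\circ$, Lemma 3.1 gives vectors
$$\mathbf L(w)P^\circ(w)t=(\sqrt p\,x,\sqrt q\,y)\in W_N(w),$$
$$\mathbf L^\dagger(w)^*(I-P^\circ(w))^*t=(\sqrt q\,x',-\sqrt p\,y')\in W_N(w)^\perp .\tag{6.1}$$
On each closed link $e$ they define linear forms
$$\psi_e(w)t=x_e=y_e,\qquad \phi_e(w)t=x'_e=y'_e .$$

Since $\|F(w)\|\to0$ at stage $N$, these vectors are within $o_{\mathbb P}(\sqrt N)$ of $W_N(0)$ and of $W_N(0)^\perp$ respectively. Their residuals on the auxiliary links are bounded. So Proposition 5.1 applies to any fixed linear combination of them, over $t$ and $w\in\mathcal W$. By the Cramér–Wold device, the limiting empirical law over $e$ of the two families $(\psi_e(w))_w$ and $(\phi_e(w))_w$ is that of two independent centered circular Gaussian vectors.

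Given everything else, the ports are uniformly chosen closed links. Let $\Psi(w)$ and $\Phi(w)$ be the matrices whose rows are the forms $\psi_e(w)$ and $\phi_e(w)$ at the ports. In the limit, on $\mathcal B$ and conditionally on $P^\circ(\cdot)$, $\tilde{\mathsf V}$ and the covariances, these are two independent Gaussian families with i.i.d. rows. Their joint law is invariant under
$$\Psi(w)\mapsto U_1\Psi(w),\qquad \Phi(w)\mapsto U_2\Phi(w),\qquad U_1,U_2\in U(s+1).\tag{6.2}$$

*Step 3: an equation for $\tilde W$.* Decompose the $\mathcal T^\circ$-component of $V\in W_m(w)$ as $t+t'$, with $t\in W^\circ(0)$ and $t'\perp W^\circ(0)$. Let $j_{\mathcal K}$ be the value of $j$ on the $\mathcal K$-component of $V$. By Lemma 3.1, the map $V\mapsto(t,j_{\mathcal K})$ is injective, and by dimension it is bijective.

Suppose that $j$ sums to zero over the ports, and from now on write $j$ for its restriction to the ports. Lift $V$ to stage $N$ and pair it with the second vector in (6.1). The means over the auxiliary links cancel, and orthogonality gives
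$$t'=F^\circ(w)t-\omega\,\Phi(w)^*j .\tag{6.3}$$

If $j=0$, then the values of $h$ at the ports are $\Psi(w)t$. We claim that if $t=0$, then the $\mathcal K$-component of $V$ satisfies
$$\|h\|\le C\epsilon\|j\|,\qquad \epsilon=\|R(w)_{\mathcal{KK}}\|,\tag{6.4}$$
where $R(w)$ is taken at stage $m$ and $\epsilon$ is small. By Proposition 3.2, $\epsilon\to0$ in probability as $M\to\infty$.

To prove the claim, apply Lemma 3.1 with $\mathcal C=\mathcal K$. It provides $V'\in W_m(0)^\perp$, orthogonal to $\mathcal K\cap\{x=y\}$, whose $\mathcal T^\circ$-component is $t'$. Then $k=V-V'$ lies in $\mathcal K$, and
$$V=P(w)k,\qquad V'=(P(w)-I)k .$$
On $\mathcal K$ we have $P(w)=\Lambda+O(\epsilon)$. The orthogonality of $V'$ therefore reads
$$\sqrt q\,k^++\sqrt p\,k^-=O(\epsilon\|k\|),$$
while the $\mathcal K$-component of $V$ has $x=\sqrt p\,k^+$ and $y=\sqrt q\,k^-$ up to the same error. Thus $h=O(\epsilon\|k\|)$ and $\|k\|\le C\|j\|$, which proves (6.4).

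Almost surely, $\tilde{\mathsf V}$ is transversal to $W^\circ(w)$. By (6.3), the condition $t+t'\in\tilde{\mathsf V}$ is then equivalent to
$$t=K(w)\Phi(w)^*j,$$
where $K(w)$ depends only on $P^\circ(w)$ and $\tilde{\mathsf V}$. For fixed $M$ the matrix $K(w)$ is tight, because $\tilde{\mathsf V}$ has a bounded conditional density. Let $E_0$ be the projection on vectors of zero sum over the ports. Then $\tilde W(w)$ is the graph of the map
$$j\mapsto h=\big(E_0\Psi(w)K(w)\Phi(w)^*E_0+O(\epsilon)\big)j .$$

Adding an operator of norm $O(\epsilon)$ moves a graph by $O(\epsilon)$ in the Grassmannian, whatever the norm of the main term. Apply (6.2) with unitary matrices that fix the constants. It shows that the limit law of $(\tilde W(w))_{w\in\mathcal W}$ is within weak distance $o_M(1)$ of an $\mathbb H$-invariant law.

*Step 4: generating the unitary group.* Let $M\to\infty$ along a subsequence. We obtain a probability measure that dominates the limit in Proposition 3.3. It is invariant under $\mathbb H$, and under a transposition $\varsigma$ of two positive port sites. Note that $\varsigma\in\mathbb U$.

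Its stabilizer in $\mathbb U$ is a closed subgroup. The orthogonal complement of the Lie algebra of $\mathbb H$ in that of $\mathbb U$ is the space of $s\times s$ complex matrices, on which $\mathbb H$ acts irreducibly over $\mathbb R$. So the identity component of the stabilizer is either $\mathbb H$ or $\mathbb U$.

In the first case, $\varsigma$ would normalize $\mathbb H$. It would then preserve or exchange the two spaces $\{j=0\}$ and $\{h=0\}$. But for $s\ge2$, the image of $\{j=0\}$ under $\varsigma$ differs from $\{j=0\}$ and meets it nontrivially. Hence the measure is $\mathbb U$-invariant. ∎
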